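# Polynomial Inapproximability of the Largest Tensor Eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** Power methods find eigenpairs of a real symmetric tensor, but they need not find the largest one. For order $m$ and dimension $n$, the published polynomial-time guarantees for the largest-magnitude eigenvalue lose a factor $n^{\Theta(m)}$, while worst-case hardness results exclude only factors $n^{o(1)}$. We show that a polynomial loss is unavoidable. Under the randomized Exponential Time Hypothesis, there are constants $c>0$ and $m_0$ such that, for every fixed $m\ge m_0$, no polynomial-time algorithm approximates this eigenvalue within a factor $n^{cm}$. The proof encodes a formula with $\nu$ clauses as a gap problem about subspaces of a binary space of dimension only $\nu^{0.9}$. The polynomial Freiman–Ruzsa theorem then converts that problem into a tensor eigenvalue problem.

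## 1. Introduction

Eigenpairs of symmetric tensors arise in signal processing, imaging, polynomial optimization and quantum information. We use the definition of Qi [26] and Lim [24].

**Definition 1.1.** Let $\mathcal A$ be a real symmetric tensor of order $m$ and dimension $n$. A pair $(\lambda,\mathbf x)\in\mathbb R\times\mathbb R^n$ is an *eigenpair* if $\mathcal A\mathbf x^{m-1}=\lambda\mathbf x$ and $\|\mathbf x\|=1$.

The eigenvalues are the critical values of the form $\mathcal A\mathbf x^m$ on the unit sphere. The largest eigenvalue and the largest magnitude of an eigenvalue are therefore
$$\lambda_{\max}(\mathcal A)=\max_{\|\mathbf x\|=1}\mathcal A\mathbf x^m,\qquad \|\mathcal A\|=\max_{\|\mathbf x\|=1}|\mathcal A\mathbf x^m| .$$
The second quantity is the spectral norm, which governs the best rank-1 approximation of $\mathcal A$.

Kolda and Mayo [23] proved that a shifted power method converges to an eigenvalue, and noted that many starting points may be required to reach the largest. We ask how close any efficient method can come. He, Li and Zhang [18] and So [28] approximate $\|\mathcal A\|$ within roughly $n^{m/2-1}$; see also [10]. Hillar and Lim [19] showed that exact computation is NP-hard. Harrow and Montanaro [17] and Barak et al. [6] used the Exponential Time Hypothesis (ETH) to exclude constant factors and factors up to $\exp((\log n)^{1/2-\epsilon})$. To our knowledge, polynomial factors have been excluded only under average-case conjectures, such as planted clique [14] or a low-degree conjecture [29].

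We obtain a polynomial factor by a worst-case reduction.

**Theorem 1.2.** *There are constants $c>0$ and $m_0$ with the following property. For each fixed $m\ge m_0$, a randomized algorithm running in time $2^{O(\nu^{0.9})}$ maps a 3-CNF formula with $\nu$ clauses to a rational $\tau>0$ and a rational symmetric tensor $\mathcal A$ of order $m$ and dimension $n$, with $\lambda_{\max}(\mathcal A)=\|\mathcal A\|$. With probability $1-o(1)$:*

*(a) if the formula is satisfiable, then $\|\mathcal A\|\ge\tau$;*

*(b) if it is unsatisfiable, then $\|\mathcal A\|<\tau n^{-cm}$.*

Randomized ETH states that 3SAT has no bounded-error algorithm running in time $2^{o(\nu)}$. By [20], it does not matter whether $\nu$ counts variables or clauses. Since $(\log n)^{1.1}=O(\nu^{0.99})$, we obtain the following.

**Corollary 1.3.** *Assume randomized ETH and fix $m\ge m_0$. No algorithm running in time $n^{O((\log n)^{0.1})}$ approximates $\|\mathcal A\|$ within a factor $n^{cm}$.*

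Thus the best exponent attainable in polynomial time is $\Theta(m)$. In particular, no efficient choice of shifts and polynomially many starting points makes a polynomial-time power method reach $n^{-cm}\|\mathcal A\|$ on all tensors. Our $m_0$ is large, and the result says nothing about orders 3 and 4.

A subspace of $\mathbb F_2^M$ carries about $M^2$ bits, yet its indicator vector has only $2^M$ entries. The reduction exploits this surplus. In §3 we turn a gap problem about subspaces into an eigenvalue problem. The remaining sections show that the gap problem is hard even when $M\le\nu^{0.9}$. We encode a formula by a few equations over a division ring (§4), make those equations robust (§5), and represent their solutions by binary subspaces (§§6–7).

## 2. Preliminaries

All asymptotic statements refer to $\nu\to\infty$, and constants never depend on $\nu$.

### 2.1. Subspaces

We use the metric $\operatorname{dist}(U,U')=\dim(U+U')-\dim(U\cap U')$. The *defect* of $U$ for a linear map $A$ is $\dim(U+AU)-\dim U$. Its defect for a bilinear form is the rank of that form on $U\times U$. Replacing $U$ by $U'$ changes a defect by at most $2\operatorname{dist}(U,U')$.

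**Definition 2.1.** A *subspace system* on $\mathbb F_2^M$ consists of $O(1)$ linear maps, $O(1)$ bilinear forms, subspaces $E_1,\dots,E_k$ with $k=O(1)$ (repetition allowed), and an integer target $d\ge0$. The *value* of a subspace $U$ is $\sum_i\dim(U\cap E_i)$. We call $U$ a *$\rho$-solution* if its value is at least $d-\rho M$ and all its defects are at most $\rho M$.

An *extended system* also has a list of $T$ further maps, where $T$ may grow. A $\rho$-solution must then have average defect at most $\rho M$ on this list. A system is *nearly solvable* if it has an $o(1)$-solution, which in the extended case must be invariant under the list.

For a subspace $W$ of a power $V^T$, the *leading spaces* are
$$W_i=\{w_i: w\in W,\ w_1=\dots=w_{i-1}=0\}.$$
They satisfy $\sum_i\dim W_i=\dim W$.

The next fact is a version of known results on almost invariant subspaces; compare [22].

**Lemma 2.2.** *For a finite linear group $G$ and a subspace $U$, there is a $G$-invariant subspace $U'$ with $\operatorname{dist}(U',U)\le\mathbb E_{g\in G}\operatorname{dist}(U,gU)$.*

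*Proof.* The function $\Psi(U')=\mathbb E_g\operatorname{dist}(U',gU)$ is submodular, so its minimizers are closed under intersection. The smallest minimizer $U'$ is therefore invariant. Hence $\operatorname{dist}(U',U)=\Psi(U')\le\Psi(U)$. ∎

### 2.2. Combinatorial tools

The first result combines the Balog–Szemerédi–Gowers theorem [30] with the polynomial Freiman–Ruzsa theorem of Gowers, Green, Manners and Tao [15].

**Theorem 2.3.** *Let $K\ge2$. If $\mathcal P\subseteq\mathbb F_2^k$ contains at least $|\mathcal P|^3/K$ solutions of $a+b=a'+b'$, then some coset of a subspace $L$ with $|L|\le|\mathcal P|$ contains at least $K^{-O(1)}|\mathcal P|$ points of $\mathcal P$.*

**Theorem 2.4** (Bourgain and Yehudayoff [11]). *For all large $T$ there are $O(1)$ strictly increasing partial maps $[T]\to[T]$ such that the graph with edges $\{i,f(i)\}$ has edge expansion bounded below by an absolute positive constant.*

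**Theorem 2.5** ([1, 9]). *Suppose that $H:\mathbb F_2^k\to\mathbb F_2$ sums to zero over a random cube $(y_0+\sum_{i=1}^{q+1}\epsilon_iy_i)_{\epsilon\in\{0,1\}^{q+1}}$ with probability at least $1-\varepsilon$. Then $H$ agrees with a polynomial of degree at most $q$ outside an $O_q(\varepsilon)$ fraction of points.*

Theorem 2.5 extends to functions with values in any $\mathbb F_2$-vector space. Apply it to each linear functional of $H$. For small $\varepsilon$ the nearby polynomial is unique, and hence depends linearly on the functional. The errors form a linear space, so their joint support is at most twice their maximum support.

We also use that a nonzero polynomial function of degree at most $q$ on $\mathbb F_2^k$ is nonzero on at least a $2^{-q}$ fraction of points.

### 2.3. The quantum torus

Let $t$ be least such that $h^{1.9t}\ge\nu$, where $h=t^{100}$. Then $h^{1.9t}=\nu^{1+o(1)}$. By the Bombieri–Vinogradov theorem [21], there is an integer $Q\in[h^{0.4},2h^{0.4}]$ for which $(h/2,h]$ contains $\Omega(h^{0.6}/\log h)$ primes congruent to 1 modulo $Q$. Choose $t$ of them, $p_1,\dots,p_t$, and put $p=\prod_g p_g$. Let $F=\mathbb F_2(\omega)$, where $\omega$ is a primitive $p$th root of unity. Then
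$$p\le h^t,\qquad \eta:=[F:\mathbb F_2]\le\operatorname{lcm}_g(p_g-1)\le h^{0.6t+1}.\tag{2.1}$$

Let $R$ be the ring of Laurent polynomials over $F$ in $X,Z$, with $ZX=\omega XZ$. The *degree* of an element is the largest absolute value of an exponent in it. An element is *short* if its degree is $O(p/t)$, and a vector or matrix is short if its entries are.

The ring $R$ is a domain. Inverting its nonzero central elements gives a division ring $D$ of dimension $p^2$ over its center $\mathbb K=F(X^p,Z^p)$. Subspaces of $D^r$ are always right subspaces, and a *line* is a subspace of dimension one.

The ring $R$ acts on $V=F^{\mathbb Z/p}$ by $X\mathbf e_j=\mathbf e_{j+1}$ and $Z\mathbf e_j=\omega^j\mathbf e_j$. The monomials with exponents taken modulo $p$ form a basis of $\operatorname{End}V$. Matrix transposition corresponds to the $F$-linear anti-automorphism given by $X^*=X^{-1}$, $Z^*=Z$.

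**Property 2.6.** *(a) A nonzero element of degree $\delta$ has rank at least $p-4\delta$ on $V$. (b) For nonzero short $a,a'$, there are nonzero short $P,P'$ with $aP=a'P'$.*

*Proof.* For (a), write the element as $\sum_iX^iy_i(Z)$ and take the largest $i$ with $y_i\ne0$. At least $p-4\delta$ indices $j\in[\delta,p-\delta)$ have $y_i(\omega^j)\neq0$. The corresponding columns have distinct last nonzero positions. For (b), let $\delta\ge1$ bound both degrees. Seeking $P,P'$ of degree at most $3\delta$ gives more unknown coefficients than linear equations. ∎

## 3. From subspace systems to tensors

Let $n=2^M$, and index the coordinates of $\mathbb R^n$ by $\mathbb F_2^M$. For $P=(a,\xi)\in\mathbb F_2^M\times\mathbb F_2^M$, define the Pauli matrix $\sigma_P\mathbf e_y=(-1)^{\xi\cdot y}\mathbf e_{y+a}$. For a unit vector $\mathbf x$, put
$$\varphi(P)=(\mathbf x^T\sigma_P\mathbf x)^2 .$$
Then $0\le\varphi\le1$, and $\sum_P\varphi(P)=n$ by Parseval's identity. Two Pauli matrices commute or anticommute according to the symplectic form $a\cdot\xi'+a'\cdot\xi$.

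The following uncertainty relation, and its use together with Theorem 2.3, come from work on tolerant testing of stabilizer states [3, 4, 5].

**Lemma 3.1.** *If the symplectic form has rank $2r$ on a subspace $L$, then $\varphi$ sums to at most $2^{-r}|L|$ on each coset of $L$.*

*Proof.* Choose a nondegenerate $L'\subseteq L$ of dimension $2r$. The matrices $\sigma_P$, $P\in L'$, span a copy of the $2^r\times2^r$ complex matrices and are orthonormal for the normalized trace. Thus $\|\sum_{P\in L'}a_P\sigma_P\|^2\le2^r\sum a_P^2$. Multiply by any $\sigma_{P_0}$ and maximize over unit vectors $(a_P)$. This gives $\sum_{P\in P_0+L'}\varphi(P)\le2^r$. A coset of $L$ consists of $4^{-r}|L|$ cosets of $L'$. ∎

**Theorem 3.2.** *Fix $\rho>0$ and a bound on the number of items in a subspace system. There are $\beta>0$ and $m_0$ such that, in time $2^{O(M)}$, a system on $\mathbb F_2^M$ can be converted into a nonnegative rational form $f$ of degree $m_0$ in $n=2^M$ variables with the following properties.*

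*(a) If the system is nearly solvable, then $\max_{\|\mathbf x\|=1}f\ge2^dn^{-o(1)}$.*

*(b) If it has no $\rho$-solution, then $\max_{\|\mathbf x\|=1}f<2^dn^{-\beta}$.*

*Proof.* Let the maps $T_j$ consist of the identity, the map $(a,\xi)\mapsto(Aa,0)$ for each map $A$ of the system, and the map $(a,\xi)\mapsto(0,Ba)$ for the matrix $B$ of each form. Identify $E_i$ with $E_i\times0$. For $\mathbf r\in E_1\times\dots\times E_k$, define
$$g_{\mathbf r}=n^{-2}\sum_{P,Q}\varphi(P)^2\varphi(Q)^2\prod_j\varphi(P+T_jQ)\prod_i\varphi(P+r_i),\qquad f=\sum_{\mathbf r}g_{\mathbf r}^K ,$$
where $K=\lceil(k+1)/\beta\rceil$ and $\beta<1/2$ is chosen below. On the sphere, $0\le g_{\mathbf r}\le1$.

(a) If $\mathbf x$ is the normalized indicator of $U$, then $\varphi$ is the indicator of $U\times U^\perp$. For $\mathbf r\in\prod_i(U\cap E_i)$ we have $g_{\mathbf r}\ge2^{-s}$, where $s$ is the sum of the defects of $U$. This proves (a).

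(b) Suppose $f(\mathbf x)\ge2^dn^{-\beta}$. Write $\gtrsim$ and $\lesssim$ for inequalities up to factors $n^{O(\beta)}$, with implied constants independent of $\beta$.

The terms with $g_{\mathbf r}<n^{-\beta}$ contribute at most $1/n$ to $f$. Hence $\mathcal R=\{\mathbf r:g_{\mathbf r}\ge n^{-\beta}\}$ has size $\gtrsim2^d$. Put $\mathcal S=\{P:\varphi(P)\ge n^{-\beta}/2\}$, so that $|\mathcal S|\lesssim n$. Call $(P,Q,\mathbf r)$ *valid* if $\mathbf r\in\mathcal R$ and all of $P$, $Q$, $P+T_jQ$, $P+r_i$ lie in $\mathcal S$. Terms with a point outside $\mathcal S$ contribute at most $n^{-\beta}/2$ to $g_{\mathbf r}$. So there are $\gtrsim n^2|\mathcal R|$ valid triples.

By averaging, there is a set $\mathcal P\subseteq\mathcal S$ of size $\gtrsim n$, each of whose points is the first entry of $\gtrsim n|\mathcal R|$ valid triples. In particular, $\gtrsim n^2$ pairs in $\mathcal P\times\mathcal S$ have their sum in $\mathcal S$. Two applications of Cauchy–Schwarz show that $\mathcal P$ has $\gtrsim n^3$ additive quadruples. By Theorem 2.3, a coset $P_0+L$ with $|L|\lesssim n$ contains $\gtrsim n$ points of $\mathcal P$.

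Averaging again, $\gtrsim n|\mathcal R|$ pairs $(Q,\mathbf r)$ each form a valid triple with $\gtrsim n$ points of $P_0+L$. For such a pair, each of the cosets $P_0+T_jQ+L$ and $P_0+r_i+L$ contains $\gtrsim n$ points of $\mathcal S$. Only $\lesssim1$ cosets can do so. Hence $\gtrsim n|\mathcal R|$ pairs give the same list of cosets. These pairs involve $\gtrsim n$ distinct $Q$ and $\gtrsim|\mathcal R|$ distinct $\mathbf r$. Taking differences gives
$$|L_0|\gtrsim n,\quad\text{where }L_0=\{Q:T_jQ\in L\text{ for all }j\}\subseteq L,\qquad \prod_i|L\cap E_i|\gtrsim2^d .$$

Let $U=L\cap(\mathbb F_2^M\times0)$. Its value is at least $d-O(\beta)M$. The subspace $U_0=U\cap L_0$ has codimension $O(\beta)M$ in $U$, and it satisfies $AU_0\subseteq U$ and $0\times BU_0\subseteq L$. By Lemma 3.1 the symplectic form has rank $O(\beta)M$ on $L$, so $B$ has rank $O(\beta)M$ on $U\times U_0$. Thus $U$ is an $O(\beta)$-solution. For small $\beta$ it is a $\rho$-solution. ∎

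## 4. Satisfiability in the quantum torus

By a linear-size reduction [27], we may start from positive 1-in-3SAT. Here each of the $\nu$ clauses lists three variables, exactly one of which must be true.

**Definition 4.1.** A *line system* has $O(1)$ unknown nonzero vectors $w_i\in D^I$ and $O(1)$ constraints. Each constraint has the form
$$\Lambda_ew_i\in w_jD\quad\text{for all }e\in I,$$
where the $\Lambda_e$ are short $I\times I$ matrices. A *short solution* is one in which each $w_i$ is short and has a nonzero entry at a position specified with the system.

An equation $\lambda w_i=0$, for a short row $\lambda$, is expressed by including both $\mathbf e_1\lambda$ and $\mathbf e_2\lambda$ among the $\Lambda_e$. A whole list of equations therefore counts as one constraint. Vectors of different lengths can be padded with zeros.

**Theorem 4.2.** *In time $\nu^{O(1)}$ one can construct a line system with $|I|=t^{O(1)}$ that has a short solution if the formula is satisfiable and no solution otherwise.*

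### 4.1. Arrays

Put $X_g=X^{p/p_g}$ and $Z_g=Z^{p/p_g}$. These commute up to a primitive $p_g$th root of unity, and generators with different $g$ commute. Thus $D=D_1\otimes_{\mathbb K}\dots\otimes_{\mathbb K}D_t$, where $D_g$ is generated by $X_g,Z_g$. An element is *$g$-free* if it commutes with $X_g$ and $Z_g$.

Write $W_g^\alpha=X_g^{\alpha_1}Z_g^{\alpha_2}$, and let $\mathcal B=[0,h^{0.98})^2\cap\mathbb Z^2$. An *array* is an element
$$Y=\sum_{\alpha^1,\dots,\alpha^t\in\mathcal B}y(\alpha^1,\dots,\alpha^t)\,W_1^{\alpha^1}\cdots W_t^{\alpha^t}$$
with entries in $\mathbb K$. Arrays with entries in $F$ are short.

A *linear system* in unknowns $Y_j\in D$ consists of conditions "$Y_j$ is $g$-free" and equations $\sum_j\kappa_jY_j=0$ with short $\kappa_j$. A condition is *$g$-local* if it asserts $g$-freeness or is an equation with all $\kappa_j\in D_g$. Each of the following operations is expressed by a linear system of size $t^{O(1)}$ whose new unknowns are determined linearly by its input.

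*Support and axis maps.* We impose $Y=\sum_\alpha W_g^\alpha C_\alpha$ with $g$-free $C_\alpha$, where $\alpha$ ranges over a chosen subset of $\mathcal B$. Doing so for every $g$ says that $Y$ is an array supported on a chosen product set. Adding $Y'=\sum_\alpha\phi(W_g^\alpha)C_\alpha$ applies any linear map $\phi$ of $F^{\mathcal B}$ along axis $g$. All these conditions are local.

*Entrywise products.* By Behrend's theorem [7], there is $S\subseteq[0,h^{0.98}/3)^2$ with $|S|\ge h^{1.95}$ in which $\alpha+\alpha'=2\alpha''$ forces $\alpha=\alpha'$. Along each axis, map $(W_g^\alpha)^2$ to $W_g^\alpha$ for $\alpha\in S$, and map monomials with other exponents to zero. Call the composition $\Phi$. For arrays supported on $S^t$, $\Phi(YY')$ is the entrywise product $Y\odot Y'$. This use of progression-free sets is familiar from fast matrix multiplication [12]. In particular, we can multiply an unknown array entrywise by a known 0–1 mask.

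*Permutations.* Every permutation of a $t$-fold product set is a product of $2t-1$ permutations that each change only one coordinate [8]. Such a factor acts on arrays as a sum of at most $|S|$ masked cyclic shifts along one axis. We can therefore permute entries arbitrarily.

### 4.2. Fixing the scale

Freeness is not preserved when a vector is rescaled on the right. The next lemma overcomes this.

**Lemma 4.3.** *Let $\mathcal L$ be a linear system of size $t^{O(1)}$ in $Y=(Y_j)$. There are a line system of size $t^{O(1)}$, whose first vector $w$ extends $Y$, and sets $I_g$ of coordinates of $w$, such that:*

*(a) every nonzero solution of $\mathcal L$ by arrays with entries in $F$ extends to a solution by short vectors;*

*(b) in every solution, $w$ can be rescaled on the right so that $Y$ is a nonzero solution of $\mathcal L$ and, for each $g$, the subvector $w_{I_g}$ is nonzero and $g$-free.*

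*Proof.* For each $j$ and each pair $g\ne g'$, add unknown *slices* $C_{\alpha\alpha'}$, declared both $g$-free and $g'$-free, with
$$Y_j=\sum_{\alpha,\alpha'\in\mathcal B}W_g^\alpha W_{g'}^{\alpha'}C_{\alpha\alpha'} .\tag{4.1}$$
Let $w$ list all unknowns, and let $I_g$ index those declared $g$-free. Keep the equations, but replace the freeness conditions by
$$w_{I_g}\text{ and }\Theta w_{I_g}\text{ are linearly dependent, for all }g\text{ and }\Theta\in\{X_g,Z_g\}.\tag{4.2}$$

We first show that these conditions imply (b). If $w_{I_g}\ne0$, then $\Theta w_{I_g}=w_{I_g}\Theta'$ for a unique $\Theta'\ne0$. The nonzero terms in (4.1) are joint eigenvectors of the four maps $C\mapsto\Theta C\Theta'^{-1}$ belonging to $g$ and $g'$. Their joint eigenvalues are distinct, so they cannot cancel. Since $w\ne0$, some $Y_j$ is nonzero.

Consequently each pair $g,g'$ has a nonzero slice $C$, and $\Theta'=C^{-1}\Theta C$ for its four generators. Every defining relation of $D$ over $\mathbb K$ involves at most two axes. So $\Theta\mapsto\Theta'$ extends to a $\mathbb K$-algebra endomorphism of $D$. By the Skolem–Noether theorem it has the form $\Theta\mapsto\mu^{-1}\Theta\mu$. Then $w\mu^{-1}$ satisfies all the freeness conditions.

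It remains to enforce (4.2) with $O(1)$ constraints. Let $b$ be the least power of two with $b\ge\max_gp/p_g$. Let $\mathcal N\subseteq[0,b]$ be the smallest set that contains $0$, $b$ and all $p/p_g$ and $b-p/p_g$, and that contains $a\pm2^v$ whenever it contains an $a\in(0,b)$ of 2-adic valuation $v$. Then $|\mathcal N|=O(t\log b)$.

For $a\in\mathcal N^2$ put $\Xi_a=X^{a_1}Z^{a_2}$. Add vectors $w'=(w'_a)$ and $w''=(w''_{aa'})$ with intended values $w\Xi_a$ and $w\Xi_a\Xi_{a'}$. Two constraints force
$$w'_a=w\xi_a,\qquad w''_{aa'}=w\xi_a\xi'_{a'}$$
for some nonzero vectors $\xi,\xi'$. Impose the following equations, where each $\theta\in F^\times$ is the scalar that makes the equation hold for the intended values:

- $w''_{aa'}=\theta w''_{\tilde a\tilde a'}$ whenever $a+a'=\tilde a+\tilde a'$;
- $\Xi_s(w'_a)_{I_g}=\theta(w'_{a+s})_{I_g}$ whenever $\Xi_s\in\{X_g,Z_g\}$ and $a,a+s\in\mathcal N^2$.

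The intended values prove (a).

Conversely, the first family shows that $\xi$ and $\xi'$ have the same support. It also shows that if this support contains the midpoint of two points of $\mathcal N^2$, then it contains both. By the definition of $\mathcal N$, we get $\xi_a\ne0$ at a corner $a\in\{0,b\}^2$. For each generator $\Xi_s$, one of $a\pm s$ lies in $\mathcal N^2$. The second family now gives (4.2). ∎

### 4.3. Proof of Theorem 4.2

Choose $S_1\subseteq S$ of size $\lfloor|S|/2\rfloor$, and assign three distinct positions of $S_1^t$ to each clause. Let $\pi$ rotate the positions of each clause. Let $\pi_1$ cycle through the occurrences of each variable, and let $\pi_2$ cycle through all used positions. For an array $y$ supported on the used positions, consider
$$y=y\circ\pi_1,\qquad z=z\circ\pi_2\ \text{ for }z=y+y\circ\pi+y\circ\pi^2,\tag{4.3}$$
$$(y\circ\pi)\odot y=0.\tag{4.4}$$
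A satisfying assignment gives a nonzero 0–1 solution. Conversely, in a nonzero solution over $\mathbb K$, each clause has at most one nonzero entry and all clause sums are equal. The support is then a satisfying assignment.

Regard any array $y$ on $S_1^t$ as the coefficient array of a commutative polynomial $P_y(x_1,\dots,x_t)$ of degree less than $|S_1|$ in each variable. Label $S$ by distinct points of $F$. Let $y^{(0)}$ be the array of values of $P_y$ on $S^t$. Let $y^{(g)}$ be the array of values after the substitution $x_g\mapsto\omega x_g$. We use three linear systems.

- $\mathcal L_0$ says that $y$ is supported on $S_1^t$ and computes $y^{(0)},\dots,y^{(t)}$. All its conditions are local.
- $\mathcal L_1$ adds to $\mathcal L_0$ the restriction to used positions and (4.3). Let $w$ be the vector obtained from $\mathcal L_1$ by Lemma 4.3.
- $\mathcal L_2$ has an unknown $G_{ij}$ for each coordinate $i$ of $w$ and each unknown $j$ of $\mathcal L_0$. It imposes every $g$-local condition of $\mathcal L_0$ on each row $i\in I_g$. It also imposes
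$$\Phi(G_{y^{(0)},y^{(g)}})=\Phi(G_{y^{(g)},y^{(0)}})\ \text{ for all }g,\qquad\Phi(G_{y\circ\pi,\,y})=0.\tag{4.5}$$

Apply Lemma 4.3 to $\mathcal L_2$ as well, and require every column of $G$ to lie in $wD$. This is the line system.

For a satisfiable formula, take $G_{ij}=w_iv_j$, where $v$ is the solution of $\mathcal L_0$ given by the assignment. These products are arrays with entries in $F$, by the bound on the coordinates of $S$. Each of the six vectors has a known coordinate equal to $y$ or to its square in $R$. We thus have a short solution.

Conversely, take any solution and rescale as in Lemma 4.3(b). Then $y\neq0$ and $G\ne0$, since these determine the other unknowns of $\mathcal L_1$ and $\mathcal L_2$. Write $G_{ij}=w_iv_j$. For each $g$, some $w_i$ with $i\in I_g$ is nonzero and $g$-free. Cancelling it shows that $v$ satisfies the $g$-local conditions of $\mathcal L_0$. So $v$ solves $\mathcal L_0$ for some array $y'\ne0$.

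The grid has more points on each axis than the degree of a product of two of our polynomials. The first equations in (4.5) therefore say that $P_{y'}/P_y$ is invariant under each substitution $x_g\mapsto\omega x_g$. Since $\omega$ has order $p>|S|$, this ratio is constant. The last equation in (4.5) now gives (4.4), so the formula is satisfiable. ∎

## 5. Creating a gap

A *line CSP* has variables $v$, each to be assigned a line $\ell_v\subseteq D^{r_v}$ with $r_v=O(1)$. Its constraints, which may be repeated, have the form
$$\dim(\Lambda\ell_v+\Lambda'\ell_{v'})\le1$$
with short matrices $\Lambda,\Lambda'$ of bounded size. An equation $\lambda\ell_v=0$ is the special case $v'=v$, $\Lambda=\mathbf e_1\lambda$, $\Lambda'=\mathbf e_2\lambda$.

**Theorem 5.1.** *There is $\gamma>0$ such that the system of Theorem 4.2 can be converted into a line CSP with $2^{O(\sqrt t)}$ constraints as follows. If the system has a short solution, then lines with short generators satisfy all constraints. If it has no solution, then every assignment violates at least a $\gamma$ fraction.*

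*Proof.* We use a multilinear version of the Hadamard tests of [2]. Pad $I$ to $[s]^q$, where $q$ is an absolute constant and $s^5\le\sqrt t$. A table $a$ on $I^l$ has the multilinear extension
$$\hat a(y^1,\dots,y^q)=\sum_{i_1,\dots,i_l\in I}a(i_1,\dots,i_l)\prod_{u=1}^qy^u(i_{1,u},\dots,i_{l,u}),\qquad y^u\in\mathbb F_2^{[s]^l}.$$
Tensor products of arguments are taken in each of the $q$ slots. Let $\mathbf 1_c$ be the argument selecting the index $c$, and let $\delta$ have an identity matrix in each slot.

Let $\kappa(c,e,a,j)$ be the $(a,j)$ entry of $\Lambda_e$ in the $c$th constraint. Pad $\kappa$ to a table on $I^4$ that has an entry 1, and let $y_\circ$ select that entry. The intended encoding of $w_i$ is $H_i=\widehat{\kappa\otimes w_i}$. It is a polynomial of degree $q$ on $\Omega=\mathbb F_2^{qs^5}$. Consider the following $O(1)$ tests, with uniformly random arguments.

1. $H_i$ is additive in a given slot.
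2. $H_i(y\otimes r)=\hat\kappa(y)H_i(y_\circ\otimes r)$.
3. For a constraint $c$ from $w_i$ to $w_j$, the vectors $(H_i(\mathbf 1_c\otimes r_0\otimes r_u\otimes\delta))_{u=1,2}$ and $(H_j(y_\circ\otimes r_u))_{u=1,2}$ are dependent.

The intended encodings always pass.

Conversely, suppose nonzero polynomials $H_i$ of degree at most $q$ fail each test with probability less than $2^{-3q}$. Then tests 1 and 2 hold identically, so $H_i=\widehat{\kappa\otimes w_i}$ for some $w_i\ne0$. Suppose some $\Lambda_ew_i$ lies outside $w_jD$. The combination of these vectors selected by $r_0$ then lies outside $w_jD$ with probability at least $2^{-q}$. The points $r_1,r_2$ detect this with probability at least $2^{-2q}$, a contradiction. So the $w_i$ solve the line system.

*The CSP.* Fix a large constant $k$. For a run of a test and a polynomial $H_i$ used in it, form a matrix $A$ with columns in $\Omega$. Its columns are the queried points, a known point where the intended $H_i$ is nonzero, and $2k$ uniform points.

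The *view* $(i,A)$ is a variable. Its value is a line of $D$-valued polynomials of degree at most $q$, intended to be spanned by $H_i\circ A$. The *sample* $(i,y_0,\dots,y_k)$ is also a variable. Its value is a line in $D^{k+1}$, intended to contain $(H_i(y_u))_u$. We take $O(1)$ families of constraints, repeated to have equal sizes:

- each test, applied to its views;
- for each kind of view, with generator $g$, and uniform $b_0,\dots,b_k$, dependence of $(g(b_u))_u$ and the line of the sample $(i,Ab_0,\dots,Ab_k)$.

The size bound and the first assertion follow. A sample whose intended vector vanishes may be given any line with a short generator.

*Decoding.* Suppose less than a $\gamma$ fraction of the constraints fail. Below, "almost all" means all but a fraction tending to zero as $k\to\infty$ and $\gamma\to0$.

For $\mathbf y=(y_1,\dots,y_k)$, define $H_{i,\mathbf y}:\Omega\to D$ as follows. Take a generator $(a_0,\dots,a_k)$ of the sample $(i,y_0,\mathbf y)$. Set $H_{i,\mathbf y}(y_0)=a_0a_u^{-1}$, where $u\ge1$ is least with $a_u\ne0$. Use the value zero if there is no such $u$.

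The generator $g$ of a view vanishes on all of $\mathbf b=(b_1,\dots,b_k)$ with probability at most $(1-2^{-q})^k$. Hence, for almost all $(A,\mathbf b,b_0)$,
$$H_{i,A\mathbf b}(Ab_0)=g(b_0)\mu,\tag{5.1}$$
where $\mu\ne0$ does not depend on $b_0$.

For a fixed run, the images under $A$ of $k+q+2$ uniform vectors are jointly uniform, up to statistical distance $2^{q+2-k}$. Thus (5.1) shows that, for almost all $\mathbf y$, the function $H_{i,\mathbf y}$ sums to zero on almost all cubes. By Theorem 2.5 it agrees almost everywhere with a polynomial $\tilde H_{i,\mathbf y}$ of degree at most $q$.

Substitute this polynomial in (5.1). Distinct polynomials of degree at most $q$ differ on at least a $2^{-q}$ fraction of points. Therefore $\tilde H_{i,A\mathbf b}\circ A=g\mu\ne0$ for almost all $(A,\mathbf b)$.

The tuple $A\mathbf b$ is nearly uniform and nearly independent of the run. Views of different polynomials are independent given the run. So, for almost all independent choices of tuples $\mathbf y_i$, the polynomials $\tilde H_{i,\mathbf y_i}$ are nonzero and pass almost all runs of every test. For large $k$ and small $\gamma$, the line system has a solution. ∎

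## 6. From lines to subspaces

We now represent a line $uD$ by the subspace $uV\subseteq V^r$. In §§6.1–6.2, dimensions of subspaces of $V^r$ are taken over $F$.

### 6.1. Stable subspaces

Split $\mathbb Z/p$ into 30 intervals whose lengths differ by at most one, and take the corresponding coordinate projections of $V$. Do the same with 20 intervals in the Fourier basis $((\omega^{aj})_j)_a$. We call these 50 projections *windows*. A subspace of $V^r$ is *$\varepsilon$-stable* if its defect for each window, acting on all $r$ components, is at most $\varepsilon p$. Here $\varepsilon$ is a small constant.

The first lemma uses the folded Wronskian argument of Guruswami and Kopparty [16].

**Lemma 6.1.** *An $\varepsilon$-stable subspace $W\subseteq V$ has dimension or codimension $O(\varepsilon)p$.*

*Proof.* The transposed windows are again interval projections of the same sizes. Passing to the annihilator if necessary, assume $\dim W=\delta p$ with $\delta\le1/2$. By stability,
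$$\sum_{\text{Fourier }\Pi}\dim(W\cap\operatorname{im}\Pi)\ge\delta p-O(\varepsilon)p,\qquad\sum_{\text{coordinate }\Pi}\dim\Pi W\le\delta p+O(\varepsilon)p.$$
Unless $\delta=O(\varepsilon)$, some Fourier window contains a subspace $W'\subseteq W$ of dimension $u=\delta p/20-O(\varepsilon)p$, with $0<u\le p/40$. For the 30 coordinate windows, the numbers $k_\Pi=\dim(W'\cap\ker\Pi)$ sum to at least $30u-\delta p-O(\varepsilon)p$.

A basis of $W'$ has the form $j\mapsto\omega^{aj}g_i(\omega^j)$, where the $g_i$ are polynomials of distinct degrees at most $p/20$. The determinant $\det(g_i(\omega^lx))_{0\le i,l<u}$ has degree at most $up/20$. It is nonzero, because its leading coefficient is a nonzero multiple of a Vandermonde determinant.

This determinant vanishes to order at least $k_\Pi$ at $\omega^j$ whenever $j,\dots,j+u-1$ lie in the interval of $\Pi$. Each interval has at least $p/120$ such $j$. So $\sum k_\Pi\le6u$. It follows that $24u\le\delta p+O(\varepsilon)p$, and hence $\delta=O(\varepsilon)$. ∎

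The next lemma turns approximate relations on $V$ into exact relations over $D$. It is a noncommutative version of the error-locator argument of Polishchuk and Spielman [25].

**Lemma 6.2.** *For $r=O(1)$ and small $\varepsilon$, one can assign to each $\varepsilon$-stable $W\subseteq V^r$ a subspace $[W]\subseteq D^r$ such that:*

*(a) $\dim W=(\dim[W]+O(\varepsilon))p$;*

*(b) if $\Lambda$ is short and $w^T\Lambda w'$ has rank at most $\varepsilon p$ on $W\times W'$, then $u^*\Lambda u'=0$ on $[W]\times[W']$;*

*(c) if $\operatorname{dist}(W,W')\le\varepsilon p$, then $[W]=[W']$.*

*Proof.* The leading spaces of $W$ are $O(\varepsilon)$-stable, so each is nearly zero or nearly all of $V$. Suppose $s$ of them are nearly full. The projection of $W$ to those components has kernel and cokernel of dimension $O(\varepsilon)p$. After reordering the components, $W$ is therefore within $O(\varepsilon)p$ of the graph of a map $Y:V^s\to V^{r-s}$.

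By stability, $Y$ commutes with each window up to rank $O(\varepsilon)p$. So each block $Y_{ab}$ differs by rank $O(\varepsilon)p$ from both
$$\sum_{\text{coordinate }\Pi}\Pi Y_{ab}\Pi\qquad\text{and}\qquad\sum_{\text{Fourier }\Pi}\Pi Y_{ab}\Pi .$$
In the monomial basis, the first has $X$-exponents of size at most $p/20$. The second has $Z$-exponents of size at most $p/20$.

Annihilating all these differences from the left imposes $O(\varepsilon)p^2$ linear conditions. Some nonzero $P\in R$ of degree $O(\sqrt\varepsilon)p$ satisfies them. The entries of $PY$ then have both exponents small, so $PY$ represents a matrix $Q$ over $R$ of degree at most $p/19$. In the same way, $YP'=Q'$ with $P'\ne0$. Put
$$J=\begin{pmatrix}P'I_s\\Q'\end{pmatrix},\qquad J^\circ=\begin{pmatrix}-Q&PI_{r-s}\end{pmatrix}.$$
On $V$, the image of $J$ lies in the graph of $Y$, and the graph lies in the kernel of $J^\circ$.

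By Property 2.6(a), an element of degree at most $p/8$ and rank less than $p/2$ is zero. Thus $J^\circ J=0$ over $R$. Counting dimensions, we may define $[W]=\operatorname{im}_DJ=\ker_DJ^\circ$, which has dimension $s$. This gives (a). In (b) and (c), the matrices $J_W^*\Lambda J_{W'}$ and $J^\circ_{W'}J_W$, respectively, have degree at most $p/8$ and rank $O(\varepsilon)p$. They therefore vanish. ∎

### 6.2. Forcing dimension one

We use the classical method of Tsen and Lang, which solves equations over function fields by counting coefficients. Choose $\lambda\in F$ such that $X^2+\lambda X+1$ is irreducible, and choose $\zeta\in F$ with $\zeta^2=\omega$. Put
$$a(X)=X+X^{-1}+\lambda,\qquad(c_1,c_2,c_3,c_4)=(1,\ a(X),\ Z,\ a(\zeta X)Z).$$
Each $c_i$ satisfies $c_i^*=c_i$. On $D^4$, define $\langle u,u'\rangle=\sum_iu_i^*c_iu_i'$.

**Lemma 6.3.** *(a) If $u\neq0$, then $\langle u,u\rangle\ne0$. (b) For every short $G=G^*$, there are short $u$ and short $\mu\ne0$ with $\langle u,u\rangle=\mu^*G\mu$.*

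*Proof.* (a) Clear central denominators. Suppose $(u_1,u_2)\ne0$, and let $(f_1(X),f_2(X))Z^j$ be its lowest term in $Z$. The first two summands begin with
$$Z^j\big[f_1(X^{-1})f_1(X)+a(X)f_2(X^{-1})f_2(X)\big]Z^j.$$
The prime $a$ is invariant under $X\mapsto X^{-1}$. It divides a nonzero first term in the bracket to an even power, and a nonzero second term to an odd power. So the bracket is nonzero, and these two summands have even order in $Z$.

If $(u_3,u_4)\ne0$, the last two summands likewise begin with
$$Z^j\big[f_3(X^{-1})f_3(\omega X)+a(\zeta X)f_4(X^{-1})f_4(\omega X)\big]Z^{j+1}.$$
The same argument applies with the substitution $X\mapsto\omega^{-1}X^{-1}$. These summands thus have odd order in $Z$, and the two parts cannot cancel.

(b) Let $\delta\ge1$ bound the degree of $G$, and seek $u,\mu$ of degree at most $20\delta$. There are $5(40\delta+1)^2$ unknown coefficients. The element $\langle u,u\rangle-\mu^*G\mu$ is fixed by $*$ and has degree at most $41\delta$. It vanishes once its coefficients with nonnegative $X$-exponent vanish.

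This gives $(41\delta+1)(82\delta+1)$ homogeneous quadratic equations, fewer than half the number of unknowns. The Chevalley–Warning theorem provides a nonzero solution. By (a), it has $\mu\ne0$. ∎

Enlarge $y\in D^r$ by a vector $u^{ij}\in D^4$ for each $i<j$. On the enlarged space, define the *capping forms*
$$\langle u^{ij},u'^{ij}\rangle+y_i^*y_j'+y_j^*y_i'\qquad(i<j).$$

**Lemma 6.4.** *A subspace on which all capping forms vanish has dimension at most one and projects injectively to $D^r$. Every line in $D^r$ with a short generator is the projection of such a subspace with a short generator.*

*Proof.* Injectivity follows from Lemma 6.3(a). If the dimension were at least two, then for some $i<j$ the subspace would contain vectors with $(y_i,y_j)=(1,0)$ and $(0,1)$. Both have $u^{ij}=0$ by Lemma 6.3(a). The $(i,j)$ form pairs them to 1, a contradiction.

For the second claim, apply Lemma 6.3(b) to $G=y_i^*y_j+y_j^*y_i$ for each pair in turn. At each step, multiply all existing coordinates on the right by $\mu$. ∎

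### 6.3. The extended system

**Theorem 6.5.** *There is $\rho>0$ such that the formula can be converted into an extended system with $M=\eta p\,2^{O(\sqrt t)}$ and $T=\Theta(h^{0.1t})$. It is nearly solvable if the formula is satisfiable, and it has no $\rho$-solution otherwise.*

*Proof.* Take the CSP of Theorem 5.1, with all matrices padded to $r$ rows. Each constraint $(v,v',\Lambda,\Lambda')$ receives four blocks, each a power of $V$. The first three have the lengths of the enlargements of $D^{r_v}$, $D^{r_{v'}}$ and $D^r$. The fourth is $V^r$. We call the first two blocks *copies* of $v$ and $v'$. The ambient space is the sum of all blocks, viewed over $\mathbb F_2$. The system is as follows.

- The maps are the 50 windows.
- The forms are the capping forms on the first three blocks, together with $z^T\Lambda y$, $z^T\Lambda'y'$ and $z^Ty''$. Here $z$ is in the fourth block, and $y,y',y''$ are the original coordinates of the first three. Each form is summed over all constraints and composed with the trace to $\mathbb F_2$.
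- The value counts the four kinds of block with weights $1,1,2,1$. The target is $(r+3)\eta p$ per constraint.

To define the long list, number the blocks; there are fewer than $p$. Let $G$ be generated by multiplication by $\omega$ and by the map that acts as $\omega^i$ on block $i$. By the Chinese remainder theorem, $G$ is a direct product of 40 subgroups of order at most $h^{0.1t}$. These give 40 sublists.

The last sublist has a map for each $s$ from 1 to the number of blocks. This map shifts the copies of every variable cyclically by $s$. Repeat the sublists so that each has length $\Theta(h^{0.1t})$.

*Completeness.* A short element commutes with any interval projection, in either basis, up to rank $o(p)$. So for a nonzero short vector $u$, the space $uV$ is $o(1)$-stable and has dimension $(1-o(1))p$. By Property 2.6, two short generators of one line give spaces at distance $o(p)$.

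For each constraint, choose a line with a short generator that contains $\Lambda\ell_v+\Lambda'\ell_{v'}$. Enlarge this line and $\ell_v,\ell_{v'}$ by Lemma 6.4, using the same enlargement for all copies of a variable. Put the resulting spaces $uV$ in the first three blocks. In the fourth, put the annihilator of their three images in $V^r$. It is $o(1)$-stable and has dimension $(r-1-o(1))p$ or more. The direct sum is an $o(1)$-solution invariant under the long list.

*Soundness.* Let $U$ be a $\rho$-solution. The triangle inequality gives $\mathbb E_{g\in G}\operatorname{dist}(U,gU)=O(\rho)M$. By Lemma 2.2 we may assume that $U$ is a $G$-invariant $O(\rho)$-solution. The $\mathbb F_2$-span of $G$ contains $F$ and all block projections. So $U$ is a direct sum of $F$-subspaces of the blocks, and its defects for the windows and forms add over the constraints.

For all but an $O(\rho/\varepsilon)$ fraction of constraints, the four subspaces are $\varepsilon$-stable and every form has $F$-rank at most $\varepsilon p$. Apply Lemma 6.2 to such a constraint, obtaining $D$-subspaces of dimensions $s_1,\dots,s_4$. Lemma 6.4 gives $s_1,s_2,s_3\le1$ and $s_4\le r-s_3$. Hence
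$$s_1+s_2+2s_3+s_4\le r+3,$$
with equality only if $s_1=s_2=s_3=1$ and $s_4=r-1$. In that case the first two blocks project to lines satisfying the constraint, because both images annihilate a hyperplane.

The value of $U$ forces equality for all but an $O(\varepsilon+\rho/\varepsilon)$ fraction of constraints. The cyclic shifts and Lemma 6.2(c) show that a random copy and a second random copy of the same variable carry the same line, except with probability $O(\varepsilon+\rho/\varepsilon)$.

Give each variable the line of a random copy, or an arbitrary line if that copy has none. The expected fraction of violated constraints is $O(\varepsilon+\rho/\varepsilon)$. Choose $\varepsilon$ and then $\rho$ to make this less than $\gamma$. The formula is then satisfiable. ∎

## 7. Removing the long list

Theorem 3.2 permits only $O(1)$ maps. We therefore take $T$ copies of a solution and test one map of the list on each copy. The difficulty is to force the copies to agree. We attach to each copy a random certificate, chosen so that two certified copies are either very close or far apart.

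### 7.1. Random certificates

Let $L$ be a large integer constant, and put $N=L^2M$ and $\Delta=M/L$. Choose $B_1,B_2$ independently and uniformly among the bilinear forms on $\mathbb F_2^M\oplus\mathbb F_2^N$ that vanish on $\mathbb F_2^M\times\mathbb F_2^M$.

A *split* subspace $U\oplus Y$, with $U\subseteq\mathbb F_2^M$ and $Y\subseteq\mathbb F_2^N$, has *type* $(u,y)=(\dim U,\dim Y)$ and *slack*
$$\kappa=N-3y-4u.$$
A *pair* consists of split subspaces $W,W'$ of the same type such that both forms vanish on $W\times W'$ and on $W'\times W$. The distance between two pairs is the sum of the distances of their components.

**Lemma 7.1.** *For every $C_1$ there are $C_2,c_1>0$ such that, for large $L$, the following hold with probability $1-o(1)$.*

*(a) A subspace $U$ fixed in advance has an extension $U\oplus Y$ of slack $o(M)$ on which both forms vanish.*

*(b) Every pair has slack at least $-C_2M/L^2$.*

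*(c) Two pairs of the same type with slack at most $C_1\Delta$ are at distance at most $C_2\Delta$ or at least $c_1N$.*

*Proof.* There are $\Theta(2^{y(N-y)})$ subspaces of dimension $y$ in $\mathbb F_2^N$. A fraction $O(2^{-j(N-2y+j)})$ of them meet a given one in dimension $j$.

(a) Choose $y$ so that $\kappa=\sqrt N+O(1)$, and let $\mathcal Z$ count the suitable $Y$. Two candidates meeting in dimension $j$ share $2(j^2+2ju)$ linear conditions on the forms. Therefore
$$\frac{\mathbb E\mathcal Z^2}{(\mathbb E\mathcal Z)^2}\le1+\sum_{j=1}^yO\big(2^{-j(\kappa+y-j)}\big)=1+o(1),$$
and $\mathcal Z>0$ with probability $1-o(1)$.

(b) Put $v=u+y$, and write $j=\dim(W\cap W')=j_U+j_Y$. A pair imposes at least $2v^2-j^2-M^2$ independent conditions on each form. The base-2 logarithm of the number of candidates with these parameters is at most
$$2y(N-y)-j_Y(N-2y+j_Y)+O(M^2).$$
Subtracting, the logarithm of the expected number of pairs is at most
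$$(2y-j_Y)\kappa-j_Y(v-j)+O(M^2).\tag{7.1}$$
Negative slack forces $y\ge N/4$, and $M^2/N=M/L^2$. A union bound over the polynomially many parameter values gives (b).

(c) Implied constants may now depend on $C_1$, but not on $L$. We have $y\ge0.33N$ and $N+M\le1.1N$. By (7.1), we may assume that all the pairs in question satisfy $j_Y(v-j)=O(N\Delta)$. The two factors sum to at least $y$. So each pair is either *far*, meaning $j=O(M)$, or *near*, meaning $v-j=O(\Delta)$.

We count configurations consisting of a pair $(W,W')$ and a second pair $(\tilde W,\tilde W')$ at distance $2\delta<c_1N$. Write $\delta=\delta_1+\delta_2$, where $\delta_1=v-\dim(W\cap\tilde W)$ and $\delta_2=v-\dim(W'\cap\tilde W')$. The space
$$\Gamma=W\otimes W'+\tilde W\otimes\tilde W'$$
has dimension $2v^2-(v-\delta_1)(v-\delta_2)\ge v^2+v\delta-\delta^2$.

Suppose the first pair is far. There are $O(2^{(N+M)\delta})$ choices of the second. The intersection of $W+\tilde W$ and $W'+\tilde W'$ has dimension $O(M+\delta)$. Thus $\Gamma$ meets its transpose in dimension $O(M^2+\delta^2)$. Compared with (b), each form satisfies at least $2v\delta-O(M^2+\delta^2)$ further conditions.

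Suppose the first pair is near. For small $c_1$ the second is near too. Then $\delta_1=\delta/2+O(\Delta)$, and $\tilde W$ leaves only $2^{O(N\Delta)}$ choices of $\tilde W'$. The second pair has at most $2^{(N+M)\delta/2+O(N\Delta)}$ choices. Since $2v^2-j^2\le v^2+O(N\Delta)$, each form satisfies at least $v\delta-\delta^2-O(N\Delta)$ further conditions.

In both cases, the logarithm of the expected number of configurations is at most
$$O(N\Delta)-0.1N\delta+O(\delta^2).$$
For large $C_2$ and small $c_1$, a union bound excludes $C_2\Delta<2\delta<c_1N$. ∎

### 7.2. Agreement of the copies

The use of monotone expanders on leading spaces follows Dvir and Shpilka [13].

**Theorem 7.2.** *For every $\rho>0$ there are $\rho'>0$ and a randomized conversion of an extended system with parameters $M,T\to\infty$ into a subspace system of dimension $O(TM)$. With probability $1-o(1)$, near solvability is preserved, and any $\rho'$-solution of the new system yields a $\rho$-solution of the old.*

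*Proof.* The new ambient space is $(\mathbb F_2^M\oplus\mathbb F_2^N)^T$. Extend the old maps and forms by zero on $\mathbb F_2^N$, and write $\bar i=T+1-i$. Take the maps of Theorem 2.4, and close the family under inversion and under conjugation by $i\mapsto\bar i$.

The new maps are:

- the projection onto $(\mathbb F_2^M)^T$;
- each of the $O(1)$ old maps, applied to every component;
- the single map that applies the $i$th entry of the long list to component $i$;
- for each monotone map $f$, the map that moves component $i$ to $f(i)$ and deletes components outside the domain of $f$.

The new forms are $\sum_iB(w_i,w'_{\bar i})$, where $B$ is $B_1$, $B_2$ or an old form. The new value is
$$3L\dim\big(W\cap(\mathbb F_2^N)^T\big)+4L\dim\big(W\cap(\mathbb F_2^M)^T\big)+\sum_l\dim(W\cap E_l^T),$$
and the new target is $T(LN+d)$.

If $U$ witnesses near solvability, then so does $(U\oplus Y)^T$, with $Y$ from Lemma 7.1(a).

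Conversely, let $W$ be a $\rho'$-solution. Write $\varepsilon$ for any quantity that tends to zero with $\rho'$ when $L$ is fixed. Replace $W$ by the sum of its intersections with $(\mathbb F_2^M)^T$ and $(\mathbb F_2^N)^T$. This preserves its value and moves it by at most $\varepsilon TN$.

Choose a split $W^\circ\subseteq W$ of codimension at most $\varepsilon TN$ that every map sends into $W$ and on which every form vanishes. Consider the leading spaces $W_i^\circ\subseteq W_i=U_i\oplus Y_i$. Their codimensions average at most $\varepsilon N$. Monotonicity and the reversed pairing give
$$W_i^\circ\subseteq W_{f(i)},\qquad B(W_i^\circ,W^\circ_{\bar i})=0.\tag{7.2}$$
Moreover, each old map and the $i$th entry of the long list send $W_i^\circ$ into $W_i$.

By (7.2), the average of $\operatorname{dist}(W_i,W_{f(i)})$ over the edges is at most $\varepsilon N$. Edge expansion then shows that $\dim U_i$ and $\dim Y_i$ are within $\varepsilon N$ of their averages, outside an $\varepsilon$ fraction of indices. So, for all but an $\varepsilon$ fraction of $i$, we can remove at most $\varepsilon N$ dimensions from $(W_i,W_{\bar i})$ to obtain a pair of one common type $(u,y)$.

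Let $\bar d$ be the average old value of the $U_i$. We have $\dim(W\cap E_l^T)\le\sum_i\dim(U_i\cap E_l)$. The value of $W$ therefore gives
$$\bar d\ge d+L\kappa-\varepsilon N .$$
Since $\bar d=O(M)$, this shows $\kappa\le C_1\Delta$ for small $\rho'$, with $C_1$ independent of $L$. By Lemma 7.1(b), it also shows $\bar d\ge d-O(\Delta)-\varepsilon N$.

By Lemma 7.1(c), being within distance $C_2\Delta$ is an equivalence relation on these pairs. The graph is invariant under $i\mapsto\bar i$, so all but an $\varepsilon$ fraction of its edges join equivalent pairs. By expansion, one class contains all but an $\varepsilon$ fraction of the indices.

Choose $i_0$ such that both $i_0$ and $\bar i_0$ lie in this class, and put $U=U_{i_0}$. Then $U$ is within $O(\Delta)+\varepsilon N$ of every $U_i$ in the class. It follows that its old defects and its average defect on the long list are at most $O(\Delta)+\varepsilon N$. Its value is at least $d-O(\Delta)-\varepsilon N$. Choose $L$ large and then $\rho'$ small. Then $U$ is a $\rho$-solution. ∎

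## 8. Proof of the main theorem

Apply Theorems 6.5 and 7.2. By (2.1), the resulting subspace system has dimension
$$O(h^{0.1t})\cdot\eta p\,2^{O(\sqrt t)}\le h^{(1.7+o(1))t}\le\nu^{0.9}.$$
With probability $1-o(1)$, it is nearly solvable if the formula is satisfiable and has no $\rho'$-solution otherwise. Here $\rho'$ and the number of items in the system are absolute constants. Every step takes time $2^{O(\nu^{0.9})}$, even if $F$, $\omega$, $S$ and the expander are found by exhaustive search.

Theorem 3.2 now gives a nonnegative form $f$ of absolute constant degree $m_0$, in $n'\le2^{\nu^{0.9}}$ variables. Its maximum on the sphere is at least $2^d(n')^{-o(1)}$ in the first case and less than $2^d(n')^{-\beta}$ in the second.

Given $m\ge m_0$, write $m=lm_0+r$ with $0\le r<m_0$. Let $\mathcal A$ be the symmetric tensor of the form $f(\mathbf x)^lx_0^r$ in $n=n'+1$ variables. Then
$$\lambda_{\max}(\mathcal A)=\|\mathcal A\|=\theta_m(\max f)^l$$
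for a constant $\theta_m\in(0,1]$. Take $\tau$ to be a power of two within a factor two of $(2^d(n')^{-\beta/3})^l$. Since $l\ge m/(2m_0)$, Theorem 1.2 holds with $c=\beta/(4m_0)$. ∎

## 9. Conclusions

Under randomized ETH, the largest-magnitude eigenvalue of a symmetric tensor of large fixed order $m$ cannot be approximated within $n^{cm}$ in polynomial time. This matches the known algorithms up to the constant in the exponent. The lack of a global guarantee for power methods is thus a feature of the problem itself.

Several questions remain. Does polynomial inapproximability hold already for orders 3 and 4? Can the exponent be raised to $m/4-1/2$, the value suggested by average-case conjectures [29]? Can the two random forms of §7, which are the only randomness in the reduction, be chosen explicitly? Finally, is approximation within a constant factor NP-hard?
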